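\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\ka}{\kappa}
\newcommand{\dia}{\diamond}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\title[Permeability of randomly perforated domains]{Clusters of holes and the permeability of dilute randomly perforated domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the permeability of $\R^3$, randomly perforated by equal balls, at small volume fraction $\phi$. For Poisson centers, and for hard spheres obtained from them by thinning, the mean drag on a ball is shown to be the Stokes drag times $1+\frac{3}{\sqrt2}\phi^{1/2}+\frac{135}{64}\phi\ln\phi+c\phi+o(\phi)$, where $c$ is given by a two-sphere integral. This expansion was predicted by Brinkman, Childress, Howells and Hinch. The main step is the construction of an almost optimal divergence-free field, in which the no-slip condition is restored one cluster of balls at a time.
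\end{abstract}

\section{Introduction}

This paper concerns the resistance which a dilute random bed of fixed spheres offers to a slow viscous flow. We remove from $\R^3$ unit balls whose centers have intensity $n$, put $\phi=\frac{4\pi}{3}n$, and prove that the permeability $K$ satisfies
\begin{equation}\label{eq:intro}
\frac{1}{6\pi nK}=1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\ln\phi+c\,\phi+o(\phi),\qquad \phi\to0 .
\end{equation}
The centers form a Poisson process or a hard-core thinning of it, so no lower bound on the gaps between the balls is available. To our knowledge, only the leading term of \eqref{eq:intro} had been proved before.

The inverse permeability is the least dissipation among the divergence-free fields which vanish on the balls and have a given mean. The central task is to construct such a field whose dissipation is optimal up to a relative error $o(\phi)$. It is then paired with a system of forces on the balls, which gives the matching lower bound.

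\medskip

The study of \eqref{eq:intro} began with Brinkman \cite{Br}. He placed one sphere in an effective porous medium and found the term $\phi^{1/2}$, which reflects that the bed screens the flow at distance $\phi^{-1/2}$. Childress \cite{Ch} obtained the terms $\phi\ln\phi$ and $\phi$ by matched asymptotics. Howells \cite{Ho} and Hinch \cite{Hi} derived the expansion by truncating hierarchies of averaged equations, and Kim and Russel \cite{KR} continued this approach numerically. All these derivations are formal.

For periodic arrays the first correction is of the different order $\phi^{1/3}$, as computed by Hasimoto \cite{Ha}; for rigorous results on the dilute periodic limit see \cite{Al,JLP}. For random arrays, Rubinstein \cite{Ru} and Giunti and H\"ofer \cite{GH} derived Brinkman's equations for holes of critical size, and H\"ofer and Jansen \cite{HJ} described the fluctuations in that regime. Darcy's law was obtained by Beliaev and Kozlov \cite{BK} for random porous media, and by Giunti \cite{Gi} for dilute Poisson holes, with the coefficient given by the leading term of \eqref{eq:intro}. Variational bounds on $K$ are due to Doi \cite{Do} and to Rubinstein and Torquato \cite{RT}, among others. They do not determine the corrections in \eqref{eq:intro}.

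Our treatment of close balls comes from the work of Bella and Oschmann \cite{BO} on the Bogovski\u{\i} operator in randomly perforated domains, which in turn draws on \cite{GH}. They observed that, below the mean spacing, a union bound confines Poisson points to small clusters. The no-slip condition and the divergence can then be fixed in each cluster separately, at a cost which depends only on the number of its balls. We use this idea to turn an explicit approximate flow into an admissible one. Two changes are needed. In infinite volume the clusters are not of bounded size, so we use the geometric tail which the same union bound gives. Moreover, a bounded cost is affordable only for clusters of three or more balls. For single balls and for pairs the approximate flow has to be accurate enough to make the cost small.

We obtain this accuracy by expanding around Brinkman's medium, as in \cite{Ch,Ho,Hi}, and we organize the expansion by Poisson chaos. No series has to be summed. By the hypercircle identity of Prager and Synge \cite{PS}, the error in the permeability is quadratic in the error of the trial fields, and two iterations suffice.

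Two related expansions concern freely suspended particles. The formulas of Einstein and Batchelor--Green for the effective viscosity have been justified in \cite{DG1,GV} and the works cited there, and Batchelor's formula for the settling speed is the subject of the recent paper \cite{DG2}. These corrections are powers of $\phi$. For fixed particles the two-sphere terms are not integrable at infinity, and screening produces the non-analytic terms in \eqref{eq:intro}.

\section{Setting and the Main Results}

Let $\Pi$ be a Poisson point process in $\R^3$ of intensity $n$, whose points carry independent marks, uniform in $[0,1]$. We consider two models for the set $\Ob$ of obstacles.
\begin{itemize}
\item[(P)] $\Ob$ is the union of all closed unit balls with centers in $\Pi$.
\item[(H)] Some of these balls are deleted by a measurable, translation covariant rule, so that the rest are disjoint. A ball which meets no other one is kept. If two balls meet each other and no third ball, exactly the one with the smaller mark is kept. Otherwise the rule is arbitrary.
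\end{itemize}
Model (H) includes Mat\'ern's second hard-core process and random sequential adsorption. We set the viscosity to one and fix a unit vector $e$.

\begin{defin}
A stationary vector field $w$ with $\E|w|^2+\E|\nabla w|^2<\infty$ is \emph{admissible} if $\dv w=0$ in $\R^3$, $w=0$ on $\Ob$, and $\E w=e$. The \emph{resistance} of the bed is
\[
\Res:=\inf\{\E|\nabla w|^2: w\text{ admissible}\}.
\]
\end{defin}

This is the variational form of the cell problem behind Darcy's law, see \cite{RT,BK}. Thus $\Res=e\cdot K^{-1}e$, and $\Res$ divided by the intensity of the obstacles is the mean drag per ball.

The last coefficient in \eqref{eq:intro} involves the drag of two fixed balls,
\[
\capa(x):=\min\Big\{\int_{\R^3}|\nabla v|^2: v\in\dot H^1,\ \dv v=0,\ v=e\text{ on }B_1(0)\cup B_1(x)\Big\}.
\]
For one ball the minimum is $6\pi$. Let $d(r)$ be the average of $\capa(x)/12\pi$ over $|x|=r$. With Euler's constant $\gamma$, define
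\begin{align}
Q[d]&:=\lim_{\rho\to\infty}\Big(\int_0^\rho\Big(d(r)-1+\frac1r-\frac{9}{8r^2}\Big)r^2\,dr+\frac{45}{32}\ln\rho\Big),\label{eq:Q}\\
c[d]&:=\frac{763}{128}+\frac{135}{32}\gamma+\frac{459}{64}\ln3-\frac{135}{64}\ln 2+3Q[d].\notag
\end{align}

Our main result is the following.

\begin{theorem}\label{thm:P}
The limit \eqref{eq:Q} exists. In model {\rm(P)}, with $\phi=\frac{4\pi}{3}n$, we have as $n\to0$
\[
\frac{\Res}{6\pi n}=1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\ln\phi+c[d]\,\phi+o(\phi).
\]
\end{theorem}

The formal literature deals with non-overlapping spheres. As an application of the same construction we obtain the expansion in that case.

\begin{theorem}\label{thm:H}
In model {\rm(H)} let $n'$ be the intensity of the kept balls and $\phi=\frac{4\pi}{3}n'$ their volume fraction. Let $d_H(r):=1$ for $r\le2$ and $d_H(r):=d(r)$ for $r>2$. Then, as $n\to0$,
\[
\frac{\Res}{6\pi n'}=1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\ln\phi+c[d_H]\,\phi+o(\phi).
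\]
\end{theorem}

\begin{rem}
The equilibrium hard-sphere process has the same pair correlation at low density, but it is not covered by {\rm(H)}. We have not evaluated $Q[d_H]$ rigorously. A rough quadrature based on the two-sphere series of \cite{JO} suggests $c[d_H]\approx20.3$. The value usually quoted after \cite{KR} is $16.456$, and we have not located the source of this difference. Neither number is used below.
\end{rem}

\subsection{Notation}
\begin{itemize}
\item We put $\ka:=(6\pi n)^{1/2}$, so that $1/\ka$ is the screening length.
\item The parameter $\rho\ge5$ is fixed while $n\to0$, and is sent to infinity at the very end. We always assume that $n$ is small depending on $\rho$.
\item Constants in $\lesssim$ and $O(\cdot)$ are absolute. Those in $\lesssim_\rho$ and $O_\rho(\cdot)$ may depend on $\rho$.
\item For random variables and stationary fields, $\|X\|:=(\E|X|^2)^{1/2}$, and $\langle\cdot,\cdot\rangle$ is the corresponding pairing. We write $\tilde h:=h-\E h$.
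\item $G_\ka$ is convolution with the kernel whose symbol is $P(k)/(|k|^2+\ka^2)$, where $P$ is the Leray projection. On stationary fields it acts through the spectral theorem. For a distribution $h$ on $\R^3$ we set $\|h\|_{-1}^2:=\int|\nabla G_0h|^2$.
\item $\sigma_z$ is the uniform probability measure on $\partial B_1(z)$, and $\sigma:=\sigma_0$. Its symbol is $s=s(k):=\sin|k|/|k|$.
\item $D_xX:=X(\Pi\cup\{x\})-X(\Pi)$, and $\nu:=\Pi-n\,dx$. Added points carry independent marks, over which $\E$ also averages. Statements about added points hold for almost all positions.
\end{itemize}

{\bf Organization of the paper:} Section~\ref{sec:ingr} introduces the trial fields and states the probabilistic and analytical facts about them. The former are proved in Section~\ref{sec:prob}. The latter are proved in Section~\ref{sec:anal}, together with Theorem~\ref{thm:P}. Section~\ref{sec:hard} treats hard spheres.

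\section{Ingredients for the proof of Theorem~\ref{thm:P}}\label{sec:ingr}

By a \emph{force} we mean a stationary random distribution $h$, with finite second moments in $H^{-1}_{\rm loc}$, which is a locally finite sum of compactly supported pieces attached to points or pairs of points of $\Pi$. It is \emph{carried by} $\Ob$ if each piece annihilates all divergence-free $H^1_{\rm loc}$ fields that vanish on $\Ob$. We define
\[
U[h]:=-\nabla G_0\tilde h,\qquad \En(h):=\|U[h]\|^2=\langle\tilde h,G_0\tilde h\rangle,\qquad J(h):=2e\cdot\E h-\En(h).
\]
The first lemma is the hypercircle identity in our setting.

\begin{lemma}\label{lem:dual}
Suppose that admissible fields exist, and let $Z$ be the element of least norm in the closure of $\{\nabla w: w\text{ admissible}\}$. If $h$ is carried by $\Ob$ and $\En(h)<\infty$, then for every admissible $w$
\[
\Res=J(h)+\|Z-U[h]\|^2,\qquad \|Z-U[h]\|\le\|\nabla w-U[h]\|.
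\]
\end{lemma}

To define the trial fields we need Brinkman's fundamental solution \cite{Ho}. It reads $6\pi G_\ka(x)=\ka\mathsf B(\ka x)$, where for $|y|=t$ the matrix $\mathsf B(y)$ has the eigenvalues
\begin{equation}\label{eq:B}
b_\parallel=\frac{3\big(1-(1+t)\exp(-t)\big)}{t^3},\qquad b_\perp=\frac{3\big((1+t+t^2)\exp(-t)-1\big)}{2t^3}
\end{equation}
along and across $y$. By Taylor expansion, $Y:=6\pi(G_\ka-G_0)$ satisfies
\begin{equation}\label{eq:Y}
|Y|\lesssim\ka,\qquad Y(0)=-\ka I,\qquad|\nabla Y|\lesssim\ka^2,\qquad|\nabla^2Y(x)|\lesssim\ka^2/|x|.
\end{equation}
Put
\[
N:=6\pi G_\ka\sigma,\qquad M:=\sigma*N,\qquad N_0:=6\pi G_0\sigma,\qquad m:=\sigma*N_0 .
\]
These kernels are even and symmetric. $N_0$ is Stokes' flow past a ball, so $N_0=I$ on $B_1$. The kernel $m$ is the Rotne--Prager tensor \cite{RP}. With $r=|x|$, its eigenvalues along and across $x$ are
\begin{equation}\label{eq:m}
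\tfrac{3}{2r}-\tfrac1{r^3},\quad \tfrac3{4r}+\tfrac1{2r^3}\quad(r\ge2),\qquad\qquad 1-\tfrac{3r}{16},\quad 1-\tfrac{9r}{32}\quad(r\le2).
\end{equation}
Let $\mu(x):=(1+|x|)^{-1}(1+\ka|x|)^{-2}$. From \eqref{eq:B} and \eqref{eq:Y} we get
\begin{equation}\label{eq:N}
\begin{gathered}
|N|+|M|+|\nabla N|\lesssim\mu,\qquad|\nabla N(x)|\lesssim(1+|x|)^{-2},\\
\|N-N_0\|_{W^{1,\infty}(\R^3)}\lesssim\ka,\qquad\|N-(1-\ka)I\|_{W^{1,\infty}(B_1)}\lesssim\ka^2 .
\end{gathered}
\end{equation}
Since one of $|y|$, $|x-y|$ is at least $|x|/2$, we also have
\begin{equation}\label{eq:mu}
\int\mu^2\lesssim\ka^{-1},\qquad\mu(x-y)\mu(y)\lesssim\mu(x),\qquad\mu^2*\mu^2\lesssim\ka^{-1}\mu^2 .
\end{equation}

For a random field $a(x)=a(x;\Pi)$ let
\[
a\dia\nu:=\sum_{z\in\Pi}a(z;\Pi\setminus\{z\})\,\delta_z-n\,a\,dx,\qquad
F[a]:=6\pi\sum_{z\in\Pi}a(z;\Pi\setminus\{z\})\,\sigma_z .
\]
Thus $F[a]=6\pi\sigma*(a\dia\nu)+\ka^2\sigma*a$. The velocity fluctuations felt by a ball are approximated by
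\[
\xi_0:=e,\qquad\xi_{j+1}:=-M*(\xi_j\dia\nu),
\]
where the convolutions converge in $L^2$ by \eqref{eq:sko} below. We set
\[
q:=(1+\ka)e+\xi_1+\xi_2,\qquad f:=F[e+\xi_1],\qquad g_1:=F[\ka e+\xi_2].
\]
Then $f+g_1=F[q]$ puts the force $6\pi q$ on each ball.

This is not accurate enough for two points $z,z'$ with $|z-z'|\le\rho$. Call both of their balls \emph{active}, except that in model (H) with $|z-z'|\le2$ only the one with the smaller mark is active. Let $v_{zz'}$ minimize $\int|\nabla v|^2$ among the divergence-free $v\in\dot H^1$ equal to $e$ on the active balls.

To define the force of $v_{zz'}$ without using the pressure in the gap, let $\chi$ be a cut-off function which equals one on the ball of radius $\rho$ around $(z+z')/2$ and is supported in the double ball. Let $\mathcal B$ be the Bogovski\u{\i} operator of the annulus between these balls \cite[Section III.3]{Ga}, applied after subtracting the mean. Put
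\[
\Lambda_{zz'}(\psi):=\int\nabla v_{zz'}:\nabla\big(\chi\psi-\mathcal B(\nabla\chi\cdot\psi)\big).
\]
This distribution has compact support and $H^{-1}$-norm $\lesssim_\rho1$. If $\dv\psi=0$, the field in brackets is divergence-free and equals $\psi$ on both unit balls. By minimality of $v_{zz'}$, it follows that $G_0\Lambda_{zz'}=v_{zz'}$, and that $\Lambda_{zz'}$ annihilates divergence-free fields which vanish on the active balls. The pair correction is
\[
\Gamma_{zz'}:=\Lambda_{zz'}-6\pi\big(I-m(z-z')\big)e\,(\sigma_z+\sigma_{z'}),\qquad
g_2:=\sum_{\{z,z'\}\subset\Pi,\ 0<|z-z'|\le\rho}\Gamma_{zz'} .
\]
Finally, our approximate velocity is the stationary divergence-free field
\[
W:=e-N*(q\dia\nu)-G_\ka\tilde g_2,\qquad\E W=e .
\]

The next two propositions hold in both models. The first one evaluates the energies.

\begin{prop}\label{prop:energy}
We have $\En(g_1)\lesssim\ka^4$ and
\begin{align}
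J(f)+\En(g_1)&=\ka^2\Big(1+\ka+\frac{17}{30}\ka^2-n\int_{\R^3}e\cdot M^3e\,dx\Big)+O(\ka^5|\ln\ka|),\label{eq:en1}\\
\En(g_1+g_2)&=\En(g_1)+\frac{n^2}{2}\int_{|x|\le\rho}\E\|\Gamma_{0x}\|_{-1}^2\,dx+O_\rho(\ka^{9/2}).\label{eq:en2}
\end{align}
\end{prop}

Join two points if their distance is at most $\rho$, and call the connected components of $\Pi$ \emph{clusters}. For a finite connected set $A$ put
\[
\E_A X:=\E\big[X(\Pi\cup A)\,\mathbf 1_{\{\dist(\Pi,A)>\rho\}}\big].
\]
The second proposition says that $W$ is close to the flow generated by the trial force, and describes it near a cluster.

\begin{prop}\label{prop:W}
We have $\|\nabla W-U[f+g_1+g_2]\|^2\lesssim_\rho\ka^5$. Moreover, for all $y\in\R^3$:
\begin{enumerate}
\item[(a)] if $A=\{z\}$, then $\E_A\|W\|^2_{H^1(B_1(z))}\le O(n/\rho)+O_\rho(\ka^3)$;
\item[(b)] if $A=\{z,z'\}$, then $\E_A\|W-(e-v_{zz'})\|^2_{H^1(B_1(y))}\lesssim_\rho\ka$;
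\item[(c)] if $A$ has $j$ points, then $\E_A\|W\|^2_{H^1(B_1(y))}\lesssim_\rho j^6$.
\end{enumerate}
\end{prop}

The last two lemmas are our versions of the two steps in \cite{BO}. The first shows that large clusters are rare, and the second repairs a field on a single cluster.

\begin{lemma}\label{lem:count}
Let $3n|B_\rho|<1$. Then almost surely all clusters are finite. Let $X(A,\Pi)\ge0$ be invariant under joint translations, and suppose that $\E_AX(A,\cdot)\le b_j$ for all connected $A$ with $j$ points. Then the sum of $X(A,\Pi)$ over the clusters $A$ with $j$ points has mean at most $n(3n|B_\rho|)^{j-1}b_j$ per unit volume.
\end{lemma}

\begin{lemma}\label{lem:repair}
Let $A$ be a finite set and $R\ge1$. Let $B$ be a ball of radius $R$ which contains $B_1(z)$ for all $z\in A$. To each divergence-free $V\in H^1(B)$ one can linearly assign a divergence-free $V^A\in H^1(\R^3)$, supported in $\bigcup_{z\in A}B_2(z)$, such that
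\[
V^A=V\ \text{ on }\bigcup_{z\in A}B_1(z),\qquad\int V^A=0,\qquad\|V^A\|_{H^1}\lesssim R^2\|V\|_{H^1(B)}.
\]
The assignment commutes with translations.
\end{lemma}

\section{The probabilistic results}\label{sec:prob}

We use the following standard facts on the Poisson space, see \cite{La}.
\begin{itemize}
\item (Mecke formula) The expectation of $\sum X(z_1,\dots,z_j,\Pi)$, summed over distinct points of $\Pi$, equals $n^j\int\E X(z_1,\dots,z_j,\Pi\cup\{z_1,\dots,z_j\})\,dz$.
\item (Poincar\'e inequality) $\|\tilde X\|^2\le n\int\|D_xX\|^2dx$. If $X$ is in the $j$-th chaos, the right-hand side equals $j\|X\|^2$. Different chaoses are orthogonal.
\item (Skorokhod isometry) If a scalar field $a$ takes values in the $j$-th chaos, then $\int a\dia\nu$ is in the chaos of order $j+1$, and
\begin{equation}\label{eq:sko}
\Big\|\int a\dia\nu\Big\|^2=n\int\|a\|^2+n^2\iint\E[D_ya(x)D_xa(y)]\le(j+1)\,n\int\|a\|^2 .
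\end{equation}
\end{itemize}

We record three consequences for stationary objects. First, apply the Poincar\'e inequality to $\psi*h$, for test functions $\psi$ whose symbols increase to $1/|k|$, after Leray projection. This gives
\begin{equation}\label{eq:poinc}
\En(h)\le n\,\E\|D_0h\|_{-1}^2,
\end{equation}
with equality up to the factor $j$ on the $j$-th chaos. In the same way, if $D_0h$ has compact support, then $\tilde h$ has spectral density at most $n\E|\widehat{D_0h}|^2$. Second, if $a$ is stationary and lies in the chaoses of order at most two, then by \eqref{eq:sko} the spectral density of $a\dia\nu$ is $\lesssim n\|a\|^2$. Third, \eqref{eq:sko} identifies the covariance of $a\dia\nu$. For $a\in\{\xi_1,\xi_2\}$ and $T\in\{m,M\}$ it yields
\begin{equation}\label{eq:cov}
\langle a\dia\nu,T*(a\dia\nu)\rangle=n\,\E[a\cdot T(0)a]+n^2\int\E[D_xa(0)\cdot T(x)D_0a(x)]\,dx .
\end{equation}

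\begin{proof}[Proof of Lemma~\ref{lem:count}]
By the Mecke formula, the expected number of self-avoiding paths with $j$ steps from a given point is at most $(n|B_\rho|)^j$. Hence clusters are finite. A connected set of $j$ labelled points contains one of $j^{j-2}$ spanning trees. So the connected configurations with the first point fixed have volume at most $j^{j-2}|B_\rho|^{j-1}$. The Mecke formula bounds the mean in question by $n^jj^{j-2}|B_\rho|^{j-1}b_j/j!$, and $j^{j-2}/j!\le3^{j-1}$.
\end{proof}

We now collect bounds on the trial fields. The field $\xi_j$ is in the $j$-th chaos, and \eqref{eq:sko}, \eqref{eq:mu} give
\begin{equation}\label{eq:xi}
\|\xi_j\|^2\lesssim\ka^j\qquad(j\le3).
\end{equation}
From $D_z(a\dia\nu)=a(z)\delta_z+(D_za)\dia\nu$ we find $D_z\xi_1(x)=-M(x-z)e$ and
\begin{align*}
D_z\xi_2(x)&=-M(x-z)\xi_1(z)+\int M(x-y)M(y-z)e\,\nu(dy),\\
D_zD_{z'}\xi_2(x)&=\big(M(x-z)+M(x-z')\big)M(z-z')e .
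\end{align*}
Hence, by \eqref{eq:mu},
\begin{equation}\label{eq:Dxi}
\|D_z\xi_2(x)\|\lesssim\ka^{1/2}\mu(x-z),\qquad|D_zD_{z'}\xi_2(x)|\lesssim\mu(x-z).
\end{equation}
For a set $A$ of $j$ points let $q^A(x):=q(x;\Pi\cup A)$. Then $q^A=q+\sum_zD_zq+\sum_{\{z,z'\}}D_zD_{z'}q$, with sums over $A$. Using also $M=m+O(\ka)$, we obtain
\begin{equation}\label{eq:qA}
\begin{gathered}
\|q^A(x)\|\lesssim(1+j)^2,\qquad\|D_0q^A(x)\|\lesssim(1+j)\mu(x),\\
\big\|q^{\{z'\}}(z)-\big(I-m(z-z')\big)e\big\|\lesssim\ka^{1/2}.
\end{gathered}
\end{equation}

Next, $\tilde g_2$ is the sum of a first chaos $g_2'$ and a second chaos $g_2''$, with
\[
D_0g_2'=n\int_{|x|\le\rho}\Gamma_{0x}\,dx,\qquad D_0g_2''=\int_{|x|\le\rho}\Gamma_{0x}\,\nu(dx),
\]
the integrals including the mark of $x$. Therefore
\begin{equation}\label{eq:g2}
\En(g_2')\lesssim_\rho n^3,\qquad\En(g_2'')=\frac{n^2}{2}\int_{|x|\le\rho}\E\|\Gamma_{0x}\|_{-1}^2\,dx,
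\end{equation}
and the spectral densities of $g_2'$ and $g_2''$ are $\lesssim_\rho n^2(1+|k|^2)$. As $\Gamma_{zz'}$ is bounded in $H^{-1}$ and supported near $z$, \eqref{eq:B} and \eqref{eq:Y} give
\begin{equation}\label{eq:GG}
\|G_\ka\Gamma_{zz'}\|_{H^1(B_1(y))}\lesssim_\rho\mu(y-z),\qquad\|(G_\ka-G_0)\Gamma_{zz'}\|_{H^1(B_1(y))}\lesssim_\rho\ka .
\end{equation}
The first bound and the Poincar\'e inequality imply
\begin{equation}\label{eq:W2}
\E\|G_\ka\tilde g_2\|_{H^1(B_1(y))}^2\lesssim_\rho n^2\int\mu^2\lesssim\ka^3 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
{\bf Step 1: the force $f$.} We have $\E f=\ka^2e$ and $\tilde f=f_1+f_2$, where
\[
f_1=6\pi\sigma*(e\nu)+\ka^2\sigma*\xi_1,\qquad f_2=6\pi\sigma*(\xi_1\dia\nu)
\]
lie in the first and second chaos. The angular average of $e\cdot Pe$ is $2/3$. So Plancherel's theorem gives
\[
\frac{\En(f_1)}{\ka^2}=\frac2\pi\int_0^\infty s^2\Big(1-\frac{\ka^2s^2}{k^2+\ka^2}\Big)^2dk,\qquad
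\|\xi_1\|^2=\frac2\pi\int_0^\infty\frac{\ka^2k^2s^4}{(k^2+\ka^2)^2}\,dk .
\]
Since $0\le1-s^2\lesssim\min(k^2,1)$ and $\int_0^\infty s^2dk=\pi/2$, we get $\|\xi_1\|^2=\ka/2+O(\ka^2)$ and
\[
\frac{\En(f_1)}{\ka^2}+\|\xi_1\|^2=1-\frac{2}{\pi}\int_0^\infty\frac{\ka^2s^4}{k^2+\ka^2}\,dk+O(\ka^3).
\]
The function $s^4$ is the characteristic function of a sum $X$ of four independent variables, uniform in $[-1,1]$, and $\E|X|=14/15$. The subtracted term thus equals $\ka\,\E\exp(-\ka|X|)=\ka-\frac{14}{15}\ka^2+O(\ka^3)$. By \eqref{eq:cov} and $M(0)=(1-\ka+O(\ka^2))I$,
\[
\ka^{-2}\langle f_2,G_\ka f_2\rangle=\|\xi_1\|^2-\frac{\ka^2}{2}+n\int e\cdot M^3e+O(\ka^3).
\]
Together,
\begin{equation}\label{eq:step1}
2\ka^2-\En(f_1)-\langle f_2,G_\ka f_2\rangle=\ka^2\Big(1+\ka-\frac{13}{30}\ka^2-n\int e\cdot M^3e\Big)+O(\ka^5).
\end{equation}

\noindent{\bf Step 2: the force $g_1$.} Its chaos decomposition is
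\[
\tilde g_1=6\pi\ka\,\sigma*(e\nu)+\ka^2\sigma*\xi_2+6\pi\sigma*(\xi_2\dia\nu).
\]
The first term has energy exactly $\ka^4$. By \eqref{eq:cov} and \eqref{eq:Dxi}, the energy of the third term is
\[
\ka^2\|\xi_2\|^2+O\Big(n^2\ka\int\frac{\mu^2}{1+|x|}\Big)=\ka^2\|\xi_2\|^2+O(\ka^5|\ln\ka|).
\]
Let $S(k)\,dk$ be the trace of the spectral measure of $Pf_2$. By \eqref{eq:xi} we have $S\lesssim\ka^3s^2$. Since $\xi_2=-\sigma*G_\ka f_2$,
\[
\En(\ka^2\sigma*\xi_2)+\ka^2\|\xi_2\|^2=\int_{\R^3}\Big(\frac{\ka^4s^4}{|k|^2}+\ka^2s^2\Big)\frac{S(k)}{(|k|^2+\ka^2)^2}\,dk .
\]
Replacing $s^4$ and $s^2$ by $1$ in the bracket changes this by $O(\ka^5)$. The result is
\[
\int_{\R^3}\frac{\ka^2S(k)}{|k|^2(|k|^2+\ka^2)}\,dk=\En(f_2)-\langle f_2,G_\ka f_2\rangle,
\]
and the integral is $\lesssim\ka^4$. Hence $\En(g_1)\lesssim\ka^4$ and
\[
\En(g_1)=\ka^4+\En(f_2)-\langle f_2,G_\ka f_2\rangle+O(\ka^5|\ln\ka|).
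\]
Adding $J(f)=2\ka^2-\En(f_1)-\En(f_2)$ and using \eqref{eq:step1} proves \eqref{eq:en1}.

\smallskip\noindent{\bf Step 3: the cross term.} By \eqref{eq:g2}, the first chaos contributes $O_\rho(\ka^2n^{3/2})=O_\rho(\ka^5)$ to $\langle U[g_1],U[g_2]\rangle$. For the second chaos we apply the Cauchy--Schwarz inequality to the spectral densities and obtain
\[
|\langle\ka^2\sigma*\xi_2,G_0g_2''\rangle|\lesssim_\rho\int_{\R^3}\frac{\ka^2s^2}{|k|^2+\ka^2}\,\ka^{3/2}|s|\;n(1+|k|)\,\frac{dk}{|k|^2}\lesssim\ka^{9/2}.
\]
With \eqref{eq:g2} this gives \eqref{eq:en2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Let $h:=6\pi\sigma*(q\dia\nu)+\tilde g_2$. Then $W=e-G_\ka h$, and the centered part of $f+g_1+g_2$ is $h+\ka^2\sigma*(\xi_1+\xi_2)$. Using $G_0-G_\ka=\ka^2G_0G_\ka$ and $\xi_1+\xi_2=-\sigma*N*((e+\xi_1)\dia\nu)$, we find
\[
\nabla W-U[f+g_1+g_2]=\ka^2\nabla G_0\Big[(N-\sigma*\sigma*N)*\big((e+\xi_1)\dia\nu\big)+N*\big((\ka e+\xi_2)\dia\nu\big)+G_\ka\tilde g_2\Big].
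\]
The spectral densities of $(e+\xi_1)\dia\nu$, $(\ka e+\xi_2)\dia\nu$ and $\tilde g_2$ are $\lesssim_\rho n$, $n\ka^2$ and $n^2(1+|k|^2)$, respectively. So the squared norm of the right-hand side is
\[
\lesssim_\rho\ka^4\int_0^\infty\frac{\ka^2(1-s^2)^2+\ka^4(1+k^2)}{(k^2+\ka^2)^2}\,dk\lesssim\ka^5 .
\]

Let now $A$ be connected, with $j$ points. On the event $\dist(\Pi,A)>\rho$ the definitions give
\begin{equation}\label{eq:WA}
W(\,\cdot\,;\Pi\cup A)=e-\sum_{z\in A}N(\cdot-z)\,q^{A\setminus\{z\}}(z)-\sum_{\substack{\{z,z'\}\subset A\\0<|z-z'|\le\rho}}G_\ka\Gamma_{zz'}-N*(q^A\dia\nu)-G_\ka\tilde g_2 ,
\end{equation}
where the right-hand side is a function of $\Pi$. By \eqref{eq:sko} and \eqref{eq:qA}, the second moment of $\|N*(q^A\dia\nu)\|_{H^1(B_1(y))}$ is $\lesssim nj^4\int\mu^2\lesssim\ka j^4$. Together with \eqref{eq:qA}, \eqref{eq:GG} and \eqref{eq:W2}, this proves (c).

For $A=\{z,z'\}$ the last two terms of \eqref{eq:WA} are $O_\rho(\ka^{1/2})$ in mean square. With an error of the same size we can replace $N$ by $N_0$, $G_\ka$ by $G_0$, and both values of $q$ by $(I-m(z-z'))e$; see \eqref{eq:N}, \eqref{eq:GG} and \eqref{eq:qA}. What remains is $e-G_0\Lambda_{zz'}=e-v_{zz'}$. This proves (b).

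For (a) let $A=\{0\}$. All errors below are measured in $L^2(\Omega;H^1(B_1))$, with $y\in B_1$ as the variable. By \eqref{eq:W2} the term $G_\ka\tilde g_2$ is $O_\rho(\ka^{3/2})$. Since $-M*(q\dia\nu)=(1+\ka)\xi_1+\xi_2+\xi_3$, the other terms of \eqref{eq:WA} add up to $T_1+T_2+T_3$, where
\begin{align*}
T_1&=\big(e+(1+\ka)\xi_1+\xi_2+\xi_3\big)(0)-N(y)q(0),\\
T_2&=\int\big(M(x)-N(y-x)\big)\,(q\dia\nu)(dx),\qquad T_3=-\int N(y-x)\,(D_0q\dia\nu)(dx).
\end{align*}
By \eqref{eq:N} and \eqref{eq:xi},
\[
T_1=\big(\ka^2e+2\ka\xi_1+\ka\xi_2+\xi_3\big)(0)+O(\ka^2)=O(\ka^{3/2}).
\]
The matrix $M(x)$ is the average of $N(y'-x)$ over $y'\in\partial B_1$. So the kernel in $T_2$ has $H^1(B_1)$-norm $\lesssim(1+|x|)^{-2}$. By \eqref{eq:sko}, replacing $q$ by $e$ in $T_2$ costs $O(n^{1/2}\|q-e\|)=O(\ka^{3/2})$. In $T_3$ we have $D_0q=-Me+D_0\xi_2$, and by \eqref{eq:Dxi} the second part contributes $O((n\ka\int\mu^4)^{1/2})=O(\ka^{3/2})$. Hence
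\[
T_1+T_2+T_3=\int\theta(y,x)\,\nu(dx)+O(\ka^{3/2}),\qquad\theta(y,x):=\big(M(x)-N(y-x)+N(y-x)M(x)\big)e ,
\]
and $\|\theta(\cdot,x)\|_{H^1(B_1)}\lesssim(1+|x|)^{-2}$. If $\Pi$ has no point in $\bar B_\rho$, the integral over $|x|\le\rho$ equals $-n\int_{|x|\le\rho}\theta\,dx=O_\rho(\ka^2)$. The integral over $|x|>\rho$ has second moment $\lesssim n\int_{|x|>\rho}|x|^{-4}\lesssim n/\rho$. This proves (a).
\end{proof}

\section{Proofs of Lemmas~\ref{lem:dual} and~\ref{lem:repair} and of Theorem~\ref{thm:P}}\label{sec:anal}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Let $w$ be admissible. We have $\langle h,w\rangle=\E\,h(\chi w)$ for any test function $\chi$ with integral one. Averaging over translates of $\chi$ shows that this is the mean, per unit volume, of the sum of the pieces of $h$ applied to $w$. It therefore vanishes. Since $\dv w=0$,
\[
\langle U[h],\nabla w\rangle=-\langle\tilde h,w\rangle=e\cdot\E h .
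\]
Thus $\|\nabla w-U[h]\|^2=\|\nabla w\|^2-J(h)$. This identity extends to the closure of the admissible gradients, and both claims follow from $\|Z\|^2=\Res$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
On the unit ball there is a bounded linear map $H^1\to H^2$ which inverts $\curl$ on divergence-free fields \cite{CM}. Compose it with an extension operator and rescale. This gives $\Psi\in H^2(\R^3)$ with $\curl\Psi=V$ in $B$ and $\|\Psi\|_{H^2}\lesssim R^2\|V\|_{H^1(B)}$. Let $\chi$ be the indicator function of $\bigcup_{z\in A}B_{3/2}(z)$, mollified at scale $1/4$. Its $C^2$-norm is bounded by an absolute constant, however close the points of $A$ are. The field $V^A:=\curl(\chi\Psi)$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
{\bf Step 1: an admissible field.} This step is valid in both models. We apply Lemma~\ref{lem:repair} to every cluster $A$, with $B$ centered at the point of $A$ with the smallest mark. If $A$ has $j$ points, we take
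\begin{itemize}
\item $R=1$ and $V=W$ for $j=1$;
\item $R=2\rho$ and $V=W-(e-v_{zz'})$ for $A=\{z,z'\}$;
\item $R=j\rho$ and $V=W$ for $j\ge3$.
\end{itemize}
The ball $B$ may meet other clusters, but the supports of the fields $V^A$ are disjoint because $\rho\ge5$. In a cluster of two points, the kept balls are exactly the active ones, and $e-v_{zz'}$ vanishes on them. So $w:=W-\sum_AV^A$ is stationary, divergence-free, and zero on $\Ob$. Its mean is $e$, since $\int V^A=0$.

Cover $B$ by $\lesssim R^3$ unit balls. Proposition~\ref{prop:W} and Lemmas~\ref{lem:count} and~\ref{lem:repair} give
\[
\|w-W\|^2+\|\nabla(w-W)\|^2\le O\Big(\frac{n^2}{\rho}\Big)+O_\rho\Big(n\ka^3+n^2\ka+n\sum_{j\ge3}(3n|B_\rho|)^{j-1}j^{13}\Big).
\]
The second term is $O_\rho(\ka^5)$. Thus $w$ is admissible, and by the first claim of Proposition~\ref{prop:W},
\begin{equation}\label{eq:approx}
\|\nabla w-U[f+g_1+g_2]\|\le\delta,\qquad\delta:=O(\ka^2\rho^{-1/2})+O_\rho(\ka^{5/2}).
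\end{equation}

\noindent{\bf Step 2: the pair energy.} From now on we are in model (P). Write $m=m(x)$ and $v^\ast:=(N_0+N_0(\cdot-x))(I-m)e$, so that $G_0\Gamma_{0x}=v_{0x}-v^\ast$. The field $v^\ast$ is generated by the force $6\pi(I-m)e\,(\sigma_0+\sigma_x)$. Hence
\[
\int\nabla v^\ast:\nabla v_{0x}=12\pi\,e\cdot(I-m)e,\qquad\int|\nabla v^\ast|^2=12\pi\,e\cdot(I+m)(I-m)^2e,
\]
and therefore
\begin{equation}\label{eq:pair}
\|\Gamma_{0x}\|_{-1}^2=\capa(x)-12\pi\,e\cdot(I-m+m^2-m^3)e\lesssim(1+|x|)^{-4}.
\end{equation}
The bound is clear for $|x|\le5$. For $|x|>5$, the field $v_{0x}-v^\ast$ has the least energy among the divergence-free fields with the same values on the two balls. On $B_1(0)$ these values are $(m-N_0(\cdot-x)+N_0(\cdot-x)m)e$, which is $O(|x|^{-2})$ in $H^1$, and likewise on $B_1(x)$. Lemma~\ref{lem:repair}, applied to each ball, gives the bound.

Let $m_l(r):=\frac13\tr m(x)^l$ for $|x|=r$. This is the angular average of $e\cdot m^le$. By \eqref{eq:m},
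\[
m_1=\tfrac1r,\quad m_2=\tfrac{9}{8r^2}-\tfrac1{2r^4}+\tfrac1{2r^6}\quad(r\ge2),\qquad
m_1=1-\tfrac r4,\quad m_2=1-\tfrac r2+\tfrac{33}{512}r^2\quad(r\le2),
\]
and $m_3=\frac{45}{32r^3}+O(r^{-5})$ at infinity. With \eqref{eq:pair} this shows that the limit \eqref{eq:Q} exists. Direct integration gives
\begin{equation}\label{eq:mm}
\int_0^\infty\Big(m_1-\frac1r\Big)r^2dr=-\frac13,\qquad\int_0^\infty\Big(m_2-\frac9{8r^2}\Big)r^2dr=-\frac75 .
\end{equation}

\noindent{\bf Step 3: duality.} Both $f$ and $f+g_1+g_2$ are carried by $\Ob$. Lemma~\ref{lem:dual} for the second force and \eqref{eq:approx} give
\begin{equation}\label{eq:Z}
\|Z-U[f]-U[g_1+g_2]\|\le\delta .
\end{equation}
By Proposition~\ref{prop:energy} and \eqref{eq:pair}, $\En(g_1+g_2)\lesssim\ka^4$ with a constant independent of $\rho$. So Lemma~\ref{lem:dual} for $f$ yields
\[
\Res=J(f)+\|Z-U[f]\|^2=J(f)+\En(g_1+g_2)+O(\ka^2\delta).
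\]
We insert \eqref{eq:en1}, \eqref{eq:en2} and \eqref{eq:pair}, and use $4\pi n=\frac23\ka^2$:
\begin{equation}\label{eq:almost}
\frac{\Res}{\ka^2}=1+\ka+\frac{17}{30}\ka^2-n\int e\cdot M^3e+\frac23\ka^2\int_0^\rho(d-1+m_1-m_2+m_3)\,r^2dr+O(\delta).
\end{equation}

\noindent{\bf Step 4: the logarithm.} We have $M=m+O(\ka)$ everywhere. For $|x|>\rho$ we have $M(x)=\ka\mathsf B(\ka x)+O(|x|^{-2})$, and both matrices are $O(|x|^{-1})$. Hence
\begin{equation}\label{eq:M3}
n\int e\cdot M^3e=\frac23\ka^2\Big(\int_0^\rho m_3\,r^2dr+\mathcal I(\ka\rho)+O(\rho^{-1})+O_\rho(\ka)\Big),
\end{equation}
where $\mathcal I(\tau):=\frac13\int_\tau^\infty(b_\parallel^3+2b_\perp^3)\,t^2dt$. By \eqref{eq:B},
\[
\mathcal I(\tau)=\frac94\int_\tau^\infty\Big(3+\sum_{j=1}^3p_j(t)\exp(-jt)\Big)\frac{dt}{t^7},
\]
with
\begin{gather*}
p_1=-9-9t+3t^2,\qquad p_2=9+18t+3t^2-6t^3-3t^4,\\
p_3=-3-9t-6t^2+3t^3+6t^4+3t^5+t^6 .
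\end{gather*}
Let $H_l$ be the $l$-th harmonic number. Up to negative powers of $\tau$, which cancel in the sum,
\[
\int_\tau^\infty\frac{\exp(-jt)}{t^{l+1}}\,dt=\frac{(-j)^l}{l!}\big(H_l-\gamma-\ln j-\ln\tau\big)+O(\tau).
\]
Let $a_{jl}$ be $(-j)^l/l!$ times the coefficient of $t^{6-l}$ in $p_j$. Then $\sum_la_{jl}$ equals $\frac3{16}$, $0$, $\frac7{16}$ for $j=1,2,3$, and $\sum_{j,l}a_{jl}H_l=-\frac1{32}$. Consequently
\[
\mathcal I(\tau)=-\frac{45}{32}(\ln\tau+\gamma)-\frac{63}{64}\ln3-\frac{9}{128}+O(\tau).
\]
We insert this and \eqref{eq:M3} into \eqref{eq:almost}, and use \eqref{eq:mm} with $\frac{17}{30}+\frac23\big(\frac75-\frac13\big)=\frac{23}{18}$. Letting first $\ka\to0$ and then $\rho\to\infty$, we arrive at
\begin{equation}\label{eq:final}
\frac{\Res}{\ka^2}=1+\ka+\frac{15}{16}\ka^2\ln\ka+\ka^2\Big[\frac{23}{18}+\frac23\Big(\frac{45}{32}\gamma+\frac{63}{64}\ln3+\frac9{128}+Q[d]\Big)\Big]+o(\ka^2).
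\end{equation}
Since $\ka^2=\frac92\phi$, this is the assertion of Theorem~\ref{thm:P}.
\end{proof}

\section{Application to hard spheres}\label{sec:hard}

In model (H) the field $w$ from \eqref{eq:approx} is still admissible, but the trial force also acts on deleted balls. We first show that this part of it is negligible. We then compare the two models.

\subsection{Removing the forces on deleted balls}
Write $q_z:=q(z;\Pi\setminus\{z\})$ and define $g_3:=\sum_{z\in\Pi}(\alpha_zq_z\sigma_z+\beta_z)$ as follows.
\begin{itemize}
\item If the cluster of $z$ has at least three points, then $\alpha_z=6\pi$ and $\beta_z=\frac12\sum\Gamma_{zz'}$, summed over $z'\in\Pi$ with $0<|z'-z|\le\rho$.
\item If $\{z,z'\}$ is a cluster and $z$ is deleted, then $\alpha_z=6\pi$ and $\beta_z=-6\pi(I-m(z-z'))e\,\sigma_z$.
\item Otherwise $\alpha_z=0$ and $\beta_z=0$.
\end{itemize}
Both $\alpha_z$ and $\beta_z$ depend only on the points within distance $2\rho$ of $z$. They vanish if $z$ has no neighbor within distance $\rho$.

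\begin{lemma}\label{lem:g3}
The force $f+g_1+g_2-g_3$ is carried by $\Ob$, and $\En(g_3)\lesssim_\rho\ka^5$.
\end{lemma}

\begin{proof}
After subtracting $g_3$, no force remains on clusters of three or more balls. On a pair there remain $\Lambda_{zz'}$ and surface forces on the kept balls, and single balls are always kept. This proves the first claim.

For the second we use \eqref{eq:poinc}. Split $D_0g_3=h_{\rm near}+h_{\rm far}$, where $h_{\rm near}$ collects the terms with $|z|\le2\rho$, including the added point. Let $L$ be the number of points of $\Pi$ in $\bar B_{4\rho}$. If $L=0$, then $h_{\rm near}=0$. If $L=1$, then $h_{\rm near}$ is zero or equals $6\pi(q_z-(I-m(z-z'))e)\sigma_z$ for the newly formed pair. If $L=l\ge2$, it is a sum of at most $2l+1$ terms of norm $\lesssim_\rho|q_z|+l$. The Mecke formula and \eqref{eq:qA} give
\[
\E\|h_{\rm near}\|_{-1}^2\lesssim_\rho n\ka+\sum_{l\ge2}\frac{(n|B_{4\rho}|)^l}{l!}\,l^6\lesssim_\rho\ka^3 .
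\]

The far part is $h_{\rm far}=\sum_{|z|>2\rho}\alpha_z(D_0q_z)\sigma_z$. We have $|m(x)|\lesssim(1+|x|)^{-1}$, and $\alpha_z/6\pi$ is at most the number of neighbors of $z$. Hence
\[
\|h_{\rm far}\|_{-1}^2\lesssim\sum_{(z,z_1)}\sum_{(z',z_1')}\frac{|D_0q_z|\,|D_0q_{z'}|}{1+|z-z'|},
\]
where both sums run over ordered pairs of distinct points at distance at most $\rho$. We apply the Mecke formula and the second bound in \eqref{eq:qA}. If the two pairs share a point, then $|z-z'|\le2\rho$, and these terms contribute $\lesssim_\rho n^2\int\mu^2\lesssim\ka^3$. By the Hardy--Littlewood--Sobolev inequality, the other terms contribute
\[
\lesssim_\rho n^4\iint\frac{\mu(z)\mu(z')}{|z-z'|}\,dz\,dz'\lesssim n^4\|\mu\|_{L^{6/5}}^2\lesssim\ka^5 .
\]
Thus $\En(g_3)\le n\,\E\|D_0g_3\|_{-1}^2\lesssim_\rho\ka^5$.
\end{proof}

\subsection{Comparison with the Poisson model}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
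We indicate the model by a superscript. The forces $f$ and $g_1$ are the same in both. By Lemma~\ref{lem:dual}, Lemma~\ref{lem:g3} and \eqref{eq:approx},
\[
\|Z^H-U[f+g_1+g_2^H]\|\le\delta+2\En(g_3)^{1/2}=O(\delta).
\]
Subtracting \eqref{eq:Z} gives $\|Z^P-Z^H-U[g_2^P-g_2^H]\|=O(\delta)$.

Every field admissible for (P) is admissible for (H). Since $Z^H$ has the least norm in a closed affine space which contains $Z^P$,
\[
\Res^P-\Res^H=\|Z^P-Z^H\|^2 .
\]
The difference $\Gamma^P_{0x}-\Gamma^H_{0x}$ vanishes for $|x|>2$. For $|x|\le2$ the same orthogonality, now for two balls and one ball, gives
\[
\|\Gamma_{0x}^P-\Gamma_{0x}^H\|_{-1}^2=\int|\nabla(v_{0x}^P-v_{0x}^H)|^2=\capa(x)-6\pi .
\]
Formula \eqref{eq:g2} applies equally to $g_2^P-g_2^H$. Letting $\ka\to0$ and then $\rho\to\infty$, we obtain
\[
\Res^P-\Res^H=\frac23\ka^4\int_0^2\Big(d-\frac12\Big)r^2dr+o(\ka^4).
\]

A typical ball is connected through overlaps to two or more others with probability $O(n^2)$. So it is deleted with probability $\frac12n|B_2|+O(n^2)$, which means that
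\[
\frac{n'}{n}=1-\frac23\ka^2\int_0^2\frac12\,r^2dr+O(\ka^4).
\]
The last two displays give
\[
\frac{\Res^H}{6\pi n'}=\frac{\Res^P}{\ka^2}-\frac23\ka^2\int_0^2(d-1)\,r^2dr+o(\ka^2).
\]
The right-hand side is \eqref{eq:final} with $Q[d_H]$ in place of $Q[d]$. Finally, $\ka^2=\frac92\phi\,(1+O(\phi))$ for $\phi=\frac{4\pi}3n'$, so replacing $\ka^2$ by $\frac92\phi$ changes the expansion by $O(\phi^{3/2})$. This proves Theorem~\ref{thm:H}.
\end{proof}

\end{document}
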